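\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathop{\mathbf E}}
\newcommand{\Prob}{\mathop{\rm Prob}}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\one}{\mathbf 1}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}

\title{\Large\bf Local optima of randomly perturbed instances\\ can be found in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}{\small
{\bf Abstract.}
We show that an exact local optimum of a local search problem with linear costs can be found in expected polynomial time once the costs are slightly perturbed at random. The neighborhoods may be arbitrary, provided they can be searched efficiently. This yields smoothed polynomial algorithms for local Max-Cut on arbitrary graphs, and for pure Nash equilibria of congestion games and of network coordination games with any number of strategies. The proof estimates the probability of falling into a thin tube around the ill-posed data of a solution that is followed along a random path. Although the ill-posed set may have exponential degree, the estimate is polynomial in the size of the problem.
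}\end{quote}

\section{Introduction}

D.~Johnson, C.~Papadimitriou and M.~Yannakakis~\cite{JPY} asked how easy it is to find a solution that no small change can improve, and they introduced the class PLS to study this question. In the worst case the task appears to be hard. It is PLS-complete to find a cut of a weighted graph that cannot be improved by moving one vertex~\cite{SY}, and the same is true of finding a pure Nash equilibrium of a congestion game~\cite{FPT}. In practice local optima are usually found quickly.

The smoothed analysis of D.~Spielman and S.-H.~Teng~\cite{ST} was designed for discrepancies of this kind. An adversary picks the instance, and its numerical data are then perturbed by a little random noise. This leads to the following problem.
\begin{quote}
Can an exact local optimum of a perturbed instance be found in polynomial time? In particular, can this be done for Max-Cut on arbitrary graphs?
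\end{quote}
For Max-Cut on a graph with $\nu$ vertices, the best bound known to us is of order $\nu^{O(\sqrt{\log\nu})}$~\cite{CGVYZ}. The goal of this paper is to answer both questions affirmatively, by one theorem on local search with linear costs.

Our approach resembles the smoothed analysis of condition numbers by P.~B\"urgisser, F.~Cucker and M.~Lotz~\cite{BCL}. That analysis has three steps.
\begin{description}
\item[(1)] The difficulty of an input is measured by its closeness to a set of ill-posed inputs. The probability of difficulty is then the relative volume of a tube.
\item[(2)] A kinematic formula converts this volume into an average, over all positions of a test object, of how often the object meets the ill-posed set.
\item[(3)] The number of encounters is bounded for each position separately.
\end{description}
In~\cite{BCL} the test objects are subspheres and step (3) is B\'ezout's theorem. For small $\e$, the $\e$-tube around a hypersurface of degree $d$ in $S^p$ then occupies a fraction $O(dp\e/\s)$ of any cap of radius $\s$.

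In local search, the ill-posed inputs are those for which two neighboring solutions tie. They form a union of hyperplanes whose degree is in general exponential, so this estimate is too weak. Our proof has three analogous steps, with different ingredients. We carry a solution along the test object and count only the hyperplanes that belong to this solution. The test object is a random walk, and B\'ezout's theorem is replaced by an account of how much cost the solution can lose.

\subsection{Statement of the main result}

A {\em linear local search problem} consists of a finite set $S$ of states, a starting state $s_*$, a set $\cN(s)\subseteq S$ of neighbors for each state $s$, and maps $v\colon S\to\Z^n$ and $f\colon S\to\R$. The data are a vector $c\in\R^n$, and the cost of $s$ is
\[
 F_c(s):=f(s)+\langle c,v(s)\rangle .
\]
A state is a {\em local optimum} for $c$ if none of its neighbors has smaller cost. The term $f$ collects the part of the cost that is not perturbed, and it is often zero.

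We require that $f(s')\ge f(s)$ whenever $s'\in\cN(s)$ and $v(s')=v(s)$. This is automatic if $f=0$. Such neighbors never improve the cost, and we delete them from $\cN(s)$. We also fix $\Lambda\ge1$ and $N\ge2$ such that
\[
 |S|\le N,\qquad |f(s)-f(s')|\le\Lambda,\qquad \|v(s)-v(s')\|_1\le\Lambda
 \qquad(s,s'\in S).
\]
Throughout, $\|\ \|$ without an index is the maximum norm. The {\em margin} of $s$ at $c$ is
\[
 \delta(c,s):=\min_{s'\in\cN(s)}\frac{F_c(s')-F_c(s)}{\|v(s')-v(s)\|_1},
\]
with $\min\emptyset=+\infty$. Thus $s$ is a local optimum if and only if $\delta(c,s)\ge0$. In that case $\delta(c,s)$ is the distance from $c$ to the set
\[
 \Sigma_s:=\{c'\in\R^n\mid F_{c'}(s')=F_{c'}(s)\text{ for some }s'\in\cN(s)\}
\]
of data that are ill-posed for $s$, and $1/\delta(c,s)$ is a condition number.

Our algorithms see the problem only through {\em tests}. Given $(c,s,r)$ with $r\in\R$, a test returns some $s'\in\cN(s)$ with
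\[
 F_c(s')-F_c(s)<r\,\|v(s')-v(s)\|_1,
\]
or reports that $\delta(c,s)\ge r$. The choice of $s'$ may follow any fixed measurable rule. For neighborhoods of polynomial size, a test is a search through a list. For larger ones see Lemma~\ref{le:test}. We compute with real numbers and may draw uniform and Gaussian samples. Apart from setting a few parameters, the algorithms perform $O(n)$ operations per test, so we count only tests.

Let $0<a\le1$ and $K\ge1$. We call a probability density $p$ on $\R^n$ {\em $(a,K)$-regular} if there is a measurable function $q$ such that
\begin{equation}\label{eq:regular}
 p(u+w)\le q(u)\quad\text{for all $u$ and all $\|w\|\le a$},
 \qquad \int_{\R^n}(1+\|u\|)^2q(u)\,du\le K .
\end{equation}
The usual perturbations are regular, with the constants below, which are checked in the appendix. Here $\bar c\in[-1,1]^n$ and $0<\rho\le1$ are arbitrary.

\begin{center}
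{\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|c|c|}\hline
distribution of $c$ & $a$ & $K$\\ \hline
independent coordinates in $[-1,1]$, with densities & $1/(4n\phi)$ & $25$\\[-3pt]
\quad of total variation at most $2\phi$ on $\R$ & & \\ \hline
Gaussian with mean $\bar c$ and covariance $\rho^2\,{\rm id}$ & $\rho/n$ & $O(\ln 2n)$\\ \hline
uniform on the Euclidean ball of radius $\rho$ around $\bar c$ & $\rho/n^{3/2}$ & $44$\\ \hline
\end{tabular}}
\end{center}

The first row covers all unimodal densities bounded by $\phi$, and in particular uniform noise. The central result of the paper is as follows.

\begin{theorem}\label{th:main}
There is a randomized algorithm that, given $c$ and the numbers $\Lambda,N,a$, always returns a local optimum for $c$. If $c$ has an $(a,K)$-regular density, the expected number of tests is
\[
 O\!\left(\frac{K\,n^2\Lambda^2}{a^2}\,\ln^5\frac{2nN}{a}\right).
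\]
The implied constant is absolute.
\end{theorem}

The algorithm knows nothing about the distribution of $c$ except the number $a$. We deduce Theorem~\ref{th:main} from the next statement. It says that we can find a state $s$ for which $c$ is unlikely to lie in the $\e$-tube around $\Sigma_s$.

\begin{theorem}\label{th:tube}
Let $0<\e\le\frac12$ satisfy $2\e\sqrt{2n\ln(2n/\e^5)}\le a$, and put $\ell:=\ln(2n/\e)$. There is a randomized procedure {\sc Round}$_\e$ that makes
\[
 O\big(n\Lambda\ell^3(1+\|c\|)/\e\big)
\]
tests on input $c$, and either fails or returns a state $s$ with $\delta(c,s)\ge\e$. If $c$ has an $(a,K)$-regular density, then
\[
 \Prob\{\text{failure}\}\ \le\ \E\big[(1+\|c\|)\,\one_{\rm failure}\big]
 \ \le\ 3000\,\frac{Kn\Lambda}{a^2}\,\ell\,\e .
\]
\end{theorem}

The proof runs as follows. We let the data perform a random walk with steps of size about $\e$ that ends at $c$. At each step we make improving moves until none gains much. Whenever the walk is in the tube of the current state, the next step forces such a move with constant probability (Lemma~\ref{le:kick}), and the move lowers the cost by at least $\e$. The steps of the walk do not raise the cost on average. So there are only $O(1/\e)$ encounters with the tube, wherever the walk starts (Proposition~\ref{pro:count}). But the walk can take about $1/\e^2$ steps while staying in a small cube. Hence a typical step lies outside the tube. Averaging over translations of the walk (Lemma~\ref{le:kin}) shows that $c$ itself behaves like a typical step.

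Regularity can be dropped if the densities are known.

\begin{theorem}\label{th:known}
Let the coordinates of $c$ be independent, with arbitrary densities $p_i\le\phi$ on $[-1,1]$, and let $0<\eta<1$. There is a randomized algorithm that, given the ability to evaluate the $p_i$, makes $O(n^8\phi^2\Lambda^3/\eta^2)$ tests and returns a local optimum with probability at least $1-\eta$.
\end{theorem}

\begin{remark}
The moves of our algorithms improve the cost for data near $c$, and not necessarily for $c$ itself. We therefore obtain no bound for plain local search, such as the FLIP algorithm for Max-Cut. Nor do we treat densities that are both unknown and of very large variation. We have not tried to optimize the exponents.
\end{remark}

\subsection{Relation to previous work}

Earlier smoothed analyses of Max-Cut bound the number of steps of FLIP. R.~Els\"asser and T.~Tscheuschner~\cite{ET} obtained a polynomial bound for graphs of logarithmic degree, where the ill-posed set consists of polynomially many hyperplanes. M.~Etscheid and H.~R\"oglin~\cite{ER} proved a quasi-polynomial bound for all graphs. O.~Angel, S.~Bubeck, Y.~Peres and F.~Wei~\cite{ABPW} proved a polynomial bound for complete graphs with all edges perturbed; see also~\cite{BCC}. For arbitrary graphs, X.~Chen et al.~\cite{CGVYZ} reached $\phi\,\nu^{O(\sqrt{\log\nu})}$. The last four papers allow any independent densities bounded by $\phi$.

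For network coordination games, S.~Boodaghians, R.~Kulkarni and R.~Mehta \cite{BKM} obtained polynomial bounds on complete graphs and quasi-polynomial bounds on arbitrary graphs, in both cases for a constant number of strategies. For congestion games, polynomial bounds are known for exact equilibria under structural restrictions~\cite{GGM}, and for approximate equilibria~\cite{Gia}.

The results on exact solutions show that {\em every} sequence of improving moves is short. This cannot hold in the generality of Theorem~\ref{th:main}. Indeed, L.~Michel and A.~Scott~\cite{MS} showed that local search for Max-Cut can take superpolynomially many steps on perturbed instances if three vertices may move at once.

Several of our ingredients come from elsewhere. J.~Orlin, A.~Punnen and A.~Schulz~\cite{OPS} showed that approximate local optima of linear problems are easy to find. Our threshold for accepting a move is in this spirit, and the modified costs of Lemma~\ref{le:test} are familiar from scaling algorithms~\cite{SW}. R.~Beier and B.~V\"ocking~\cite{BV} proved that a {\em global} optimum of a perturbed problem has a large margin, and exploited this by increasing the precision in rounds. H.~R\"oglin and S.-H.~Teng~\cite{RT} turned such a scheme into bounds on the expected time, and \S\ref{se:expect} follows their pattern. Those margin estimates rest on global optimality and do not apply to a local optimum chosen by an algorithm. Theorem~\ref{th:tube} fills this gap.

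Following a solution along a path of inputs is the idea of homotopy methods for polynomial systems~\cite{SS}. Our count of encounters is related to Doob's upcrossing inequality and Tanaka's formula, and the chain in \S\ref{se:known} imitates a diffusion with a prescribed speed measure~\cite{RY}. The skipping of idle steps in \S\ref{se:skip} resembles the walk on spheres~\cite{Mul}.

\smallskip
Section~\ref{se:prelim} collects three elementary tools. Section~\ref{se:tubes} proves the theorems, and Section~\ref{se:appl} applies them. The appendix verifies the table above.

\section{Preliminaries}\label{se:prelim}

\subsection{Margins and tests}

\begin{lemma}\label{le:test}
{\rm(i)} For all $c,c'$ and $s$ we have $\delta(c',s)\ge\delta(c,s)-\|c-c'\|$.

{\rm(ii)} If $v$ takes values in $\{0,1\}^n$, a test can be carried out by one call to a routine that, for arbitrary data in $\R^n$, finds a neighbor of smaller cost or reports that there is none.
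\end{lemma}

\begin{proof}
Write $\Delta=v(s')-v(s)$. Part (i) follows from $|\langle c-c',\Delta\rangle|\le\|c-c'\|\,\|\Delta\|_1$. For (ii) put $c'_i=c_i+r(2v_i(s)-1)$. We have $\Delta_i\le0$ if $v_i(s)=1$, and $\Delta_i\ge0$ if $v_i(s)=0$. Hence $F_{c'}(s')-F_{c'}(s)=F_c(s')-F_c(s)-r\|\Delta\|_1$.
\end{proof}

\subsection{Following a state along a path}

Fix $\e>0$. An {\em $\e$-descent} at $c$ replaces the current state $s$ by the neighbor returned by the test $(c,s,-\e)$, for as long as there is one. Each replacement is called a {\em pivot}. A pivot lowers $F_c$ by more than $\e$, because $v(s')-v(s)$ is a nonzero integer vector. The descent ends in a state of margin at least $-\e$.

Let $c_0,c_1,\ldots$ be a sequence in $\R^n$. Put $s_{-1}:=s_*$, and let $s_t$ be the result of the $\e$-descent at $c_t$ started from $s_{t-1}$. We call $s_t$ the {\em tracked state}. It depends only on $c_0,\ldots,c_t$. Let $\Pi_T$ be the total number of pivots at the times $0,\ldots,T$, and put
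\[
 M_T:=\sum_{t=1}^T\big\langle c_t-c_{t-1},\,v(s_{t-1})-v(s_*)\big\rangle .
\]

\begin{lemma}\label{le:budget}
For every sequence and every $T$ we have $\ \e\,\Pi_T\le\Lambda(1+\|c_T\|)+M_T$.
\end{lemma}

\begin{proof}
Let $V_t:=F_{c_t}(s_t)-F_{c_t}(s_*)$, and let $g_t:=F_{c_t}(s_{t-1})-F_{c_t}(s_t)$ be the gain of the descent at time $t$. Then $V_0=-g_0$, and for $t\ge1$
\[
 V_t-V_{t-1}=-g_t+\big\langle c_t-c_{t-1},\,v(s_{t-1})-v(s_*)\big\rangle .
\]
Summing gives $\sum_{t=0}^Tg_t=M_T-V_T$. The left side is at least $\e\Pi_T$, and $|V_T|\le\Lambda(1+\|c_T\|)$.
\end{proof}

\subsection{A kinematic inequality}

The next lemma is an analogue of step (2) of the scheme, for the group of translations. In our application $\omega$ is the shape of a path together with a marked point on it, and $z(\omega)$ is the displacement from the start to the marked point.

\begin{lemma}\label{le:kin}
Let $c$ have an $(a,K)$-regular density. Let $\omega$ be a random element independent of $c$, and let $z=z(\omega)\in\R^n$. Suppose that a measurable set $B$ of pairs $(u,\omega)$ satisfies
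\[
 \Prob_\omega\{(u,\omega)\in B\}\le\beta\,(1+\|u\|)\qquad\text{for every }u\in\R^n .
\]
Then
\[
 \E\big[(1+\|c\|)\,\one\{\|z\|\le a,\ (c-z,\omega)\in B\}\big]\le2K\beta .
\]
\end{lemma}

\begin{proof}
Fix $\omega$ with $\|z\|\le a$ and substitute $c=u+z$. By (\ref{eq:regular}),
\[
 \int(1+\|c\|)\,\one_B(c-z,\omega)\,p(c)\,dc\ \le\ 2\int(1+\|u\|)\,\one_B(u,\omega)\,q(u)\,du .
\]
Now average over $\omega$ and use Fubini's theorem.
\end{proof}

\section{On the tube around the ill-posed data of the tracked state}\label{se:tubes}

In \S\S\ref{se:count}--\ref{se:tubeproof} we fix $\e$ as in Theorem~\ref{th:tube} and put
\[
 \s:=2\e\sqrt n,\qquad A:=\sqrt{2\ln(2n/\e^5)},\qquad T:=\big\lceil a^2/(A\s)^2\big\rceil .
\]
The hypothesis on $\e$ says that $A\s\le a$. It follows that
\begin{equation}\label{eq:param}
 A\s\sqrt{T-1}\le a,\qquad A\s\sqrt T\le2,\qquad T\le\e^{-2},\qquad 1\le A^2\le10\ell .
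\end{equation}
Let $(W_t)_{t\ge0}$ be a random walk in $\R^n$ with $W_0=0$ and independent standard Gaussian increments. For a fixed starting point $u\in\R^n$ we consider the path $c_t:=u+\s W_t$ and its tracked states $s_t$. Stopping times refer to the filtration of the walk. We abbreviate
\[
 P:=\Lambda(5+\|u\|)/\e .
\]

\subsection{Bounding the number of encounters}\label{se:count}

\begin{lemma}\label{le:kick}
Let $\theta$ be a stopping time, let $r>0$, and let $H$ be an integer with $\s\sqrt H\ge\sqrt n\,(r+\e)$. On the event that $\theta<\infty$ and $\delta(c_\theta,s_\theta)<r$, the conditional probability of a pivot at one of the times $\theta+1,\ldots,\theta+H$, given the walk up to time $\theta$, is at least $1/7$.
\end{lemma}

\begin{proof}
Choose $s'\in\cN(s_\theta)$ with $F_{c_\theta}(s')-F_{c_\theta}(s_\theta)<r\|\Delta\|_1$, where $\Delta=v(s')-v(s_\theta)$. Given the past, $\langle c_{\theta+H}-c_\theta,\Delta\rangle$ is a centered Gaussian variable with standard deviation
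\[
 \s\sqrt H\,\|\Delta\|_2\ \ge\ (r+\e)\|\Delta\|_1 .
\]
A standard Gaussian variable is below $-1$ with probability greater than $1/7$. So with at least this probability the inner product is at most $-(r+\e)\|\Delta\|_1$, and then $\delta(c_{\theta+H},s_\theta)<-\e$. Since $\delta(c_{\theta+H},s_{\theta+H})\ge-\e$, the state has changed.
\end{proof}

The following bound takes the place of B\'ezout's theorem. It does not depend on the number of hyperplanes.

\begin{proposition}\label{pro:count}
For every $u\in\R^n$,
\[
 \E\,\#\{0\le t<T\mid\delta(c_t,s_t)<\e\}\ \le\ 7P .
\]
\end{proposition}

\begin{proof}
The state $s_{t-1}$ is independent of the increment $c_t-c_{t-1}$, so $\E M_T=0$. The usual bound for the maximum of Gaussian variables and (\ref{eq:param}) give
\[
 \E\|\s W_T\|\le\s\sqrt{2T\ln 2n}\le A\s\sqrt T\le2 .
\]
Hence $\E\Pi_T\le P$ by Lemma~\ref{le:budget}. Lemma~\ref{le:kick} with $\theta=t$, $r=\e$ and $H=1$ shows that
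\[
 \Prob\{\delta(c_t,s_t)<\e\}\le7\Prob\{\text{there is a pivot at time }t+1\}.
\]
Summing over $t<T$ proves the claim.
\end{proof}

\subsection{Skipping the idle steps}\label{se:skip}

Following all $T$ steps would take time of order $\e^{-2}$. A bound on the expected running time requires order $\e^{-1}$, up to logarithms. We achieve this by jumping ahead whenever the margin is large.

Let $J$ be the number of powers of two in $[1,T]$. By (\ref{eq:param}), $J\le1+2\log_2(1/\e)\le2/\e$. Put
\[
 \kappa:=\lceil5nA^2\rceil,\qquad x:=\lceil20P\rceil,\qquad Q:=(J+1)(J\kappa x+3)+P .
\]

\medskip\noindent{\bf Procedure} {\sc Round}$_\e(c)$.
\begin{enumerate}
\item Draw $\tau$ uniformly from $\{0,\ldots,T-1\}$, and draw $W_\tau$. If $\|\s W_\tau\|>a$, fail. Otherwise put $u:=c-\s W_\tau$, $t:=0$ and $s:=s_*$.
\item Replace $s$ by the result of the $\e$-descent at $c_t=u+\s W_t$.
\item If $t=\tau$, go to step 4. Otherwise let $h$ be the largest power of two in $[1,T]$ with $\delta(c_t,s)\ge A\s\sqrt h$, or $h:=1$ if there is none. Put $t:=\min\{t+h,\tau\}$, draw $W_t$ conditionally on the values drawn so far, and go to step 2.
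\item If $\delta(c_\tau,s)\ge\e$, return $s$. Otherwise fail.
\end{enumerate}
The procedure also fails if steps 2 and 3 require more than $Q$ tests in total.

\medskip
Note that $c_\tau=c$. The draw in step 3 is explicit. For $t<t'\le\tau$, the vector $W_{t'}$ is conditionally Gaussian with mean $W_t+\frac{t'-t}{\tau-t}(W_\tau-W_t)$ and covariance $\frac{(t'-t)(\tau-t')}{\tau-t}\,{\rm id}$. The time $t'$ depends only on values already drawn. For the analysis we may therefore assume that the whole walk $W$ was drawn in advance, independently of $\tau$ and $c$.

Steps 2--4 depend only on $u$ and on $\omega:=(W,\tau)$. We now study them for a fixed $u$. Let $\cG$ be the event that
\[
 \|W_{t'}-W_t\|\le A\sqrt{t'-t}\qquad\text{for all }0\le t<t'\le T .
\]
A union bound over at most $T^2$ pairs and $n$ coordinates gives
\begin{equation}\label{eq:good}
 \Prob\{\text{not }\cG\}\le2nT^2e^{-A^2/2}=T^2\e^5\le\e .
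\end{equation}

\begin{proposition}\label{pro:run}
For every fixed $u\in\R^n$, the probability over $\omega$ that steps {\rm2--4} end in failure is at most $7P/T+4\e$.
\end{proposition}

\begin{proof}
We first ignore the limit of $Q$ tests. Call the times at which step 2 is executed {\em visits}. Call $h$ the {\em level} of a visit at which step 3 chooses $h$. Every visit except the last has a level.

\medskip\noindent{\bf Claim A.} On $\cG$, the state after step 2 at a visit $t$ is the tracked state $s_t$, and the procedure makes at most $\Pi_T$ pivots.

\medskip
We use induction over the visits. If $h=1$, no time is skipped. If $h>1$, then $\delta(c_t,s_t)\ge A\s\sqrt h$. By $\cG$ and Lemma~\ref{le:test}(i), we have $\delta(c_{t'},s_t)\ge0$ for $t\le t'\le\min\{t+h,\tau\}$. So the tracked state makes no pivot at the skipped times, and the claim follows.

\medskip\noindent{\bf Claim B.} $\Prob\{\cG\text{ and }\Pi_T>P\}\le\e$.

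\medskip
On $\cG$ we have $\|c_T\|\le\|u\|+2$. By Lemma~\ref{le:budget}, $\Pi_T>P$ then implies $M_T>2\Lambda$. Each increment of $M_T$ is conditionally a centered Gaussian variable of variance at most $\s^2\Lambda^2$. The exponential Markov inequality and (\ref{eq:param}) yield
\[
 \Prob\{M_T>2\Lambda\}\le\exp\big(-2/(T\s^2)\big)\le e^{-A^2/2}\le\e .
\]

\medskip\noindent{\bf Claim C.} Let $h$ be a power of two with $2h\le T$. The probability that $\cG$ holds, $\Pi_T\le P$, and there are more than $\kappa x$ visits of level $h$ is at most $\e^2$.

\medskip
Put $r:=A\s\sqrt{2h}$ and $H:=\kappa h$. Since $\e\le r/2$, we have $n(r+\e)^2\le4.5\,nA^2\s^2h\le\s^2H$, so Lemma~\ref{le:kick} applies. Let $\theta_1$ be the first time $t$ with $\delta(c_t,s_t)<r$, and let $\theta_{k+1}$ be the first such time with $t\ge\theta_k+H$.

On $\cG$, a visit $t$ of level $h$ satisfies $\delta(c_t,s_t)<r$, by Claim A and the choice of $h$. It therefore lies in one of the intervals $[\theta_k,\theta_k+H)$. Visits of level $h$ are at least $h$ apart, so each interval contains at most $\kappa$ of them. If there are more than $\kappa x$ such visits, then $\theta_{x+1}\le T$.

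Let $I_k$ be the indicator of a pivot in $(\theta_k,\theta_k+H]$. By Lemma~\ref{le:kick}, on $\{\theta_k<\infty\}$ the conditional expectation of $2^{-I_k}$ at time $\theta_k$ is at most $13/14$. Since $I_k$ is determined by time $\theta_{k+1}$, successive conditioning gives
\[
 \E\big[\one\{\theta_x<\infty\}\,2^{-(I_1+\cdots+I_x)}\big]\le(13/14)^x .
\]
If $\theta_{x+1}\le T$, the first $x$ of these intervals are disjoint subsets of $(0,T]$, so $I_1+\cdots+I_x\le\Pi_T$. Using $(13/14)^{10}<1/2$ and $P\ge5/\e$, we get
\[
 \Prob\{\theta_{x+1}\le T,\ \Pi_T\le P\}\le2^P(13/14)^x\le2^{-P}\le\e^2 .
\]
This proves Claim C.

\medskip
By (\ref{eq:good}) and Claims B and C, the following holds outside an event of probability at most $2\e+J\e^2\le4\e$: the event $\cG$ occurs, $\Pi_T\le P$, and each level $h\le T/2$ has at most $\kappa x$ visits. The one remaining level exceeds $T/2$ and has at most two visits. Counting the last visit, there are at most $J\kappa x+3$ visits.

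Each visit uses at most $J+1$ tests besides those that produce pivots. So the limit $Q$ is respected, and step 4 is reached with the state $s_\tau$. Finally, $\tau$ is uniform and independent of $W$, so Proposition~\ref{pro:count} gives $\Prob\{\delta(c_\tau,s_\tau)<\e\}\le7P/T$.
\end{proof}

\subsection{Moving the path: proof of Theorem~\ref{th:tube}}\label{se:tubeproof}

A returned state has margin at least $\e$ at $c$, by step 4. If the procedure passes step 1, then $\|u\|\le\|c\|+1$. Since $J=O(\ell)$ and $\kappa=O(n\ell)$, the number of tests is at most $Q+1=O(n\Lambda\ell^3(1+\|c\|)/\e)$.

Let $B$ be the set of pairs $(u,\omega)$ for which steps 2--4 fail. We have
\[
 \frac1T\le\frac{A^2\s^2}{a^2}\le\frac{40\,n\ell\e^2}{a^2},
 \qquad P\le\frac{5\Lambda(1+\|u\|)}{\e}.
\]
By Proposition~\ref{pro:run}, the hypothesis of Lemma~\ref{le:kin} therefore holds with $\beta:=1404\,n\Lambda\ell\e/a^2$. We apply the lemma with $z=\s W_\tau$. It shows that failures after step 1 contribute at most $2K\beta$ to $\E[(1+\|c\|)\one_{\rm failure}]$.

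By (\ref{eq:param}), failure in step 1 is impossible on $\cG$. The event $\cG$ is independent of $c$, and $\E(1+\|c\|)\le K$ by (\ref{eq:regular}) with $w=0$. So, by (\ref{eq:good}), failures in step 1 contribute at most $K\e$. The sum $2K\beta+K\e$ is below the asserted bound.\qed

\subsection{The expected running time: proof of Theorem~\ref{th:main}}\label{se:expect}

The function $2\e\sqrt{2n\ln(2n/\e^5)}$ is increasing on $(0,\frac12]$, and it exceeds $1$ at $\e=\frac12$. Let $\e_0$ be the largest number $2^{-k}$, $k\ge1$, at which it is at most $a$. Put $\e_j:=2^{-j}\e_0$, and let $j_*$ be the first index with $\e_{j_*}\le1/N$.

The algorithm runs {\sc Round}$_{\e_j}(c)$ for $j=0,\ldots,j_*$ until one round returns a state. If all rounds fail, it performs plain local search from $s_*$, using the tests $(c,s,0)$. This takes at most $N$ tests. In either case the output is a local optimum.

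Put $L:=\ln(2nN/a)$. By the maximality of $\e_0$ we have $1/\e_0=O(\sqrt{nL}/a)$. Moreover $j_*=O(L)$, and $\ln(2n/\e_j)=O(L)$ for all $j\le j_*$. Round $0$ makes $O(Kn\Lambda L^3/\e_0)$ tests in expectation. Round $j\ge1$ is run only if round $j-1$ has failed. By both assertions of Theorem~\ref{th:tube}, its expected number of tests is
\[
 O\Big(\frac{n\Lambda L^3}{\e_j}\Big)\cdot O\Big(\frac{Kn\Lambda L\,\e_{j-1}}{a^2}\Big)
 =O\Big(\frac{Kn^2\Lambda^2L^4}{a^2}\Big).
\]
The final local search contributes $N\cdot O(Kn\Lambda L\e_{j_*}/a^2)=O(Kn\Lambda L/a^2)$. Adding these terms proves the theorem.\qed

\subsection{Extension to arbitrary densities: proof of Theorem~\ref{th:known}}\label{se:known}

We replace the Gaussian walk by a chain that has mean zero steps away from the boundary of the cube, and whose stationary density dominates that of $c$. Note that $\phi\ge\frac12$. Put
\[
 \e:=\frac{\eta}{300\,n^4\phi\Lambda},\qquad w:=2n\e,\qquad T:=\lceil w^{-2}\rceil,\qquad b:=\frac1{2(n+1)} .
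\]
On $[-1,1]$ define the densities $\tilde p_i:=(np_i+\frac12)/(n+1)$, and let $\tilde p$ be their product. Then $b\le\tilde p_i\le\phi$, and the density of $c$ is at most $(1+1/n)^n\tilde p\le e\,\tilde p$.

Consider the following Markov chain on $[-1,1]^n$. At the point $y$, choose an index $i$ and a sign uniformly. If $y_i\pm w\in[-1,1]$, replace $y_i$ by $y_i\pm w$ with probability $b/\tilde p_i(y_i)$. In all other cases stay at $y$. The probability flux between two such points equals $\frac b{2n}\prod_{j\ne i}\tilde p_j(y_j)$ in both directions. So the chain is reversible with respect to $\tilde p$.

The algorithm draws $\tau$ uniformly from $\{0,\ldots,T-1\}$ and runs the chain for $\tau$ steps from $c$. It reads the resulting path backwards as $c_0,\ldots,c_\tau=c$, and computes the tracked state $s_\tau$. Since $M_\tau\le Tw\Lambda$, Lemma~\ref{le:budget} bounds the number of tests by
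\[
 T+(2+Tw)\Lambda/\e=O(\Lambda/\e^2),
\]
as asserted.

Suppose first that $c$ has the density $\tilde p$. By reversibility, we may then regard $c_0,\ldots,c_\tau$ as the beginning of a stationary chain $c_0,\ldots,c_T$ that is independent of $\tau$. Given that the chain is at $y$, the mean of the $i$th coordinate of its next step vanishes if $|y_i|\le1-w$. Otherwise this mean has absolute value at most $wb/(2n\tilde p_i(y_i))$. Under $\tilde p$, the absolute value of the mean therefore has expectation at most $w^2b/n$. Consequently $\E M_T\le Tw^2b\Lambda\le\Lambda$, and Lemma~\ref{le:budget} gives
\[
 \E\Pi_T\le3\Lambda/\e .
\]

Assume that $\|c_t\|\le1-w$ and $\delta(c_t,s_t)<\e$. Choose $s'\in\cN(s_t)$ attaining the margin, put $\Delta=v(s')-v(s_t)$, and choose $i$ with $|\Delta_i|\ge\|\Delta\|_1/n$. With probability at least $b/(2n\phi)\ge1/(8n^2\phi)$, the next step changes the $i$th coordinate by $-w\,{\rm sign}\,\Delta_i$. This lowers the cost of $s'$ relative to $s_t$ by at least $2\e\|\Delta\|_1$, and so it forces a pivot. Since $\Prob\{\|c_t\|>1-w\}\le2n\phi w$, we obtain
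\[
 \Prob\{\delta(c_\tau,s_\tau)<\e\}\ \le\ 2n\phi w+\frac{8n^2\phi}{T}\cdot\frac{3\Lambda}{\e}\ \le\ 100\,n^4\phi\Lambda\e=\frac\eta3 .
\]
Under the true density of $c$ this probability is at most $e$ times as large, and hence less than $\eta$.\qed

\section{Applications}\label{se:appl}

In this section we call random data {\em $\phi$-smooth} if they are independent and have densities on $[-1,1]$ of total variation at most $2\phi$. The other rows of the table give analogous statements for Gaussian noise and for uniform noise in a ball. Theorem~\ref{th:known} gives high probability versions for arbitrary known densities bounded by $\phi$.

\subsection{Local Max-Cut}

Consider a graph with $\nu$ vertices and $m\ge1$ weighted edges. A cut is {\em locally maximal} if moving a single vertex to the other side does not increase its weight.

\begin{corollary}\label{cor:cut}
For every graph with $\phi$-smooth edge weights, a locally maximal cut can be found with an expected number
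\[
 O\big(m^6\phi^2(\nu+\ln2\phi)^5\big)
\]
of tests, each of which takes time $O(m+\nu)$.
\end{corollary}

\begin{proof}
Let $S$ be the set of cuts, let $v(s)\in\{0,1\}^m$ indicate the edges cut by $s$, let $c$ be the negative of the weight vector, and let $f=0$. Apply Theorem~\ref{th:main} with $n=\Lambda=m$, $N=2^\nu$ and $a=1/(4m\phi)$.
\end{proof}

The same bound on the number of tests holds if up to $k$ vertices may move at once. For fixed $k$ the expected time is thus polynomial. This includes the case $k=3$, in which plain local search can be superpolynomial~\cite{MS}.

For single moves, much less randomness is enough. Suppose that the perturbed edges cover all non-isolated vertices, and that the other edges have arbitrary fixed weights in $[-1,1]$. We put the fixed weights into $f$. Moving a non-isolated vertex still changes $v$, so Theorem~\ref{th:main} applies. Hence it suffices to perturb one edge at each vertex.

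\subsection{Congestion games}

A congestion game has $k$ players and a set $E$ of resources. Each player chooses a subset of $E$ from a given family of strategies. A resource $e$ used by $j$ players costs each of them $c_{e,j}$.

\begin{corollary}
Suppose that the costs $c_{e,j}$ are $\phi$-smooth. Suppose also that the strategies of each player are either listed explicitly or are the paths between two given vertices of an acyclic network with arc set $E$. Then a pure Nash equilibrium can be found in expected time polynomial in the size of the game and in $\phi$.
\end{corollary}

\begin{proof}
Let $S$ be the set of strategy profiles, with unilateral deviations as neighbors. Put $v_{e,j}(s)=1$ if at least $j$ players use $e$, and $v_{e,j}(s)=0$ otherwise. Then $\langle c,v(s)\rangle$ is Rosenthal's potential~\cite{Ros}. A deviation changes it by exactly the change in the cost of the deviating player, so its local optima are the equilibria.

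We apply Theorem~\ref{th:main} with $n=\Lambda=k|E|$ and $N=2^{k|E|}$. For listed strategies a test is a search through the lists. For networks, Lemma~\ref{le:test}(ii) reduces a test to $k$ shortest path computations, which are easy in an acyclic network for arc costs of any sign.
\end{proof}

For listed strategies one can also keep the costs monotone in $j$, by perturbing their nonnegative increments. The coordinates of $v$ are then integers between $0$ and $k$, and we may take $\Lambda=k^2|E|$.

\subsection{Network coordination games}

Here the players are the $\nu$ vertices of a graph with $m\ge1$ edges, and each has $k\ge2$ strategies. Every edge carries a $k\times k$ matrix, which pays both endpoints the entry selected by their strategies.

\begin{corollary}
If the matrix entries are $\phi$-smooth, a pure Nash equilibrium can be found in expected time polynomial in $\nu$, $k$ and $\phi$, on every graph.
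\end{corollary}

\begin{proof}
Let $v(s)$ indicate the selected entries, and let $c$ be the negative of the vector of all entries. A deviation lowers $\langle c,v(s)\rangle$ exactly when it benefits the deviating player. Apply Theorem~\ref{th:main} with $n=mk^2$, $\Lambda=2m$ and $N=k^\nu$.
\end{proof}

\subsection{Constraint satisfaction and tours}

For a family of weighted Boolean constraints of any arity, let $v(s)$ indicate the constraints satisfied by the assignment $s$. For the traveling salesman problem, let $v(s)$ indicate the edges of the tour $s$. In both cases $f=0$ and $\Lambda=n$.

Let $k$ be fixed and let the weights be $\phi$-smooth. Theorem~\ref{th:main} then finds, in expected polynomial time, an assignment that no change of at most $k$ variables improves, and a tour that no exchange of at most $k$ edges improves. For constraints we assume only that each can be evaluated in polynomial time.

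\section*{Appendix}

We verify (\ref{eq:regular}) for the three rows of the table. In the first two, $q$ is a product of functions $q_i$ of one variable with $\int q_i\le1+1/n$, so that $\int q\le e$.

{\em Bounded variation.} Let $q_i(y)$ be $p_i(y)$ plus the variation of $p_i$ on $[y-a,y+a]$. Then $p_i(y+w)\le q_i(y)$ for $|w|\le a$, and $\int q_i\le1+2a\cdot2\phi=1+1/n$. The support of $q$ lies in $[-2,2]^n$, so $K=25>9e$ is admissible.

{\em Gaussian noise.} Let $\gamma$ be the centered Gaussian density of variance $\rho^2$, and put $q_i(y):=\gamma\big(\max\{|y-\bar c_i|-a,0\}\big)$. Then $\int q_i=1+2a/(\rho\sqrt{2\pi})\le1+1/n$. Under the normalized density $q/\int q$, the norm $\|u\|$ is stochastically at most $2+\max_i|g_i|$, with independent standard Gaussian variables $g_i$. This gives $K=O(\ln2n)$.

{\em Uniform noise in a ball.} A vector with $\|w\|\le\rho/n^{3/2}$ has Euclidean norm at most $\rho/n$. Let $q$ equal the constant value of $p$ on the concentric ball of radius $\rho(1+1/n)$, and zero elsewhere. Then $\int q\le e$ and $\|u\|\le3$ on the support, so $K=44>16e$ is admissible.\qed

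\end{document}
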